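\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Hy{\mathbb H}
\def\M{\mathcal M}
\def\F{\mathcal F}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\om{\omega}
\def\si{\sigma}
\def\ka{\kappa}
\def\na{\nabla}
\def\pa{\partial}
\def\rad{\mathrm{rad}}

\title{Symmetry of extremals for Hardy--Sobolev--Maz'ya inequalities and logarithmic Hardy--Sobolev--Maz'ya inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the extremals of the Hardy--Sobolev--Maz'ya inequality are cylindrically symmetric for an explicit range of repulsive Hardy potentials, in every dimension and every codimension $k\geq2$. This range is asymptotically optimal as the exponent tends to $2$. For the logarithmic Hardy--Sobolev--Maz'ya inequality we solve the symmetry problem completely: in all dimensions and codimensions, the extremals are symmetric if and only if the symmetric extremal is linearly stable, and the transition occurs at a single value of the coupling constant. The proof needs no formula for the symmetric extremal.
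\end{abstract}

\section{Introduction}
Let $m\geq0$, $k\geq2$ and $n=m+k$, and write the points of $\R^n$ as $(x,y)\in\R^m\times\R^k$. For $c>-(k-2)^2/4$ put
\[
J_c[u]=\int_{\R^n}\Big(|\na u|^2+c\,\frac{u^2}{|y|^2}\Big)dxdy,\qquad \Lambda=c+\frac{(k-2)^2}4 .
\]
Given $2<p<2n/(n-2)$, the Hardy--Sobolev--Maz'ya inequality \cite{Maz} reads
\begin{equation}\label{eq:HSM}
J_c[u]\geq S\Big(\int_{\R^n}|u|^p\,|y|^{\frac{p(n-2)}2-n}dxdy\Big)^{2/p},\qquad u\in C_0^\infty(\R^n\setminus\{y=0\}).
\end{equation}
The best constant $S>0$ is attained in the completion of this space \cite{BT,CW,Mu}. A function is called \emph{cylindrically symmetric} if it depends only on $x$ and $|y|$. When the extremals have this symmetry, finding $S$ reduces to an ordinary differential equation \cite{MS}. Symmetry is known for $c\leq0$, where rearrangements and moving planes apply \cite{SSW,GM}. For $c>0$ the two weights compete, and Gazzini and Musina \cite{GM} showed that symmetry is broken when
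\begin{equation}\label{eq:GM}
\Lambda\geq\frac{k-1}{p-2}.
\end{equation}

If $m=0$, then \eqref{eq:HSM} is the Caffarelli--Kohn--Nirenberg inequality. Its radial extremal is explicit, and is linearly unstable exactly when $\Lambda>4(k-1)/(p^2-4)$ \cite{FS}. Dolbeault, Esteban and Loss \cite{DEL} proved symmetry in the whole complementary range, and Fan, Li and Zhang \cite{FLZ} recently extended this theorem to all powers of the gradient. For $m\geq1$ the symmetric extremal is in general not explicit, and we know of no explicit range of symmetry with $c>0$ in the literature (see the survey in \cite[Appendix B]{CMN}).

Our first result provides such a range.

\begin{theorem}\label{thm:power}
Let $m\geq0$, $k\geq2$, $2<p<2n/(n-2)$, and let $\be$ be the positive root of
\begin{equation}\label{eq:beta}
\frac{p+2}{p-2}\,\be^2=m\be+k-1 .
\end{equation}
Then every extremal of \eqref{eq:HSM} is cylindrically symmetric provided that
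\begin{equation}\label{eq:range}
0<\sqrt\Lambda\leq\frac{2\be}{p-2}-\frac m2 .
\end{equation}
The right hand side is larger than $(k-2)/2$, so \eqref{eq:range} always contains an interval of positive values of $c$.
\end{theorem}

As $p\to2$, the square of the right hand side of \eqref{eq:range} is equivalent to $(k-1)/(p-2)$. By \eqref{eq:GM}, the range is therefore asymptotically optimal for all $m$ and $k$. For $m=0$ it is exactly $\Lambda\leq4(k-1)/(p^2-4)$, and we obtain a short new proof of the theorem of \cite{DEL} for extremals. For $m\geq1$ and fixed $p$ we do not claim that \eqref{eq:range} is optimal, and we do not determine the exact threshold for \eqref{eq:HSM}.

We do determine it for the logarithmic form of the inequality. Let $\si>0$ and take $p=2(n+\si)/(n+\si-2)$. Then \eqref{eq:HSM} and Jensen's inequality give
\begin{equation}\label{eq:log}
\int_{\R^n}u^2\ln\frac{u^2}{|y|^\si}\,dxdy\leq\frac{n+\si}2\ln\big(C\,J_c[u]\big)\qquad\text{if }\int_{\R^n}u^2\,dxdy=1 .
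\end{equation}
We consider \eqref{eq:log} for functions with $J_c[u]<\infty$ and $\int u^2\ln(1+|y|)<\infty$. It belongs to the same family as the logarithmic Hardy inequalities of \cite{DDFT} and the logarithmic trace inequalities of Nguyen \cite{N}. In \cite{N} the best constants are computed in the radial class only, and the comparison of restricted and unrestricted constants was the starting point of this work.

Let us call an extremal of \eqref{eq:log} within the cylindrically symmetric class \emph{linearly stable} if the second variation of the inequality at it is nonnegative in all directions. Our main result says that this local condition is equivalent to global optimality.

\begin{theorem}\label{thm:log}
Let $m\geq0$, $k\geq2$ and $\si>0$. There is a number $c_*=c_*(k,\si)$ with
\begin{equation}\label{eq:cstar}
\frac{(k-2)\si}4<c_*<\frac{(k-1)\si}4
\end{equation}
such that the following hold.
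\begin{description}
\item (i) If $0<c\leq c_*$, the extremal of \eqref{eq:log} is unique up to sign, dilations and translations in $x$. It is a multiple of $e^{-|x|^2/2}U(|y|)$, where $U>0$ solves
\[
-U''-\frac{k-1}rU'+\Big(\frac c{r^2}+\si\ln r\Big)U=U\ln U^2 .
\]
\item (ii) If $c>c_*$, every extremal within the cylindrically symmetric class is linearly unstable. Extremals of \eqref{eq:log} exist, and none of them is cylindrically symmetric.
\end{description}
\end{theorem}

The closest result is that of Dolbeault and Zuniga \cite{DZ}, who found the exact symmetry range for another family of weighted logarithmic Sobolev inequalities. There, as in \cite{DEL,FLZ}, the radial extremal and the threshold are explicit. Here we have no formula for $U$, and $c_*$ is characterized by a one-dimensional eigenvalue problem.

Both proofs use moments of a solution against a first spherical harmonic. A reflection argument gives these moments a sign, and suitable multipliers turn them into a strictly monotone quantity which vanishes at both ends of the radial variable. The identities are of Kazdan--Warner type \cite{KW}. The idea of choosing Pohozaev multipliers by solving a differential equation comes from the uniqueness theory of radial solutions \cite{SW}, and the passage to hyperbolic space comes from \cite{CFMS,MS}. Cap symmetrization and reflection of Jacobi fields are also used in \cite{FLZ}, for isoperimetric sets. The additional ingredient which gives the exact threshold is the pointwise comparison in Lemma \ref{lem:compare}.

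Section 2 contains the lemmas common to both proofs. Theorem \ref{thm:power} is proved in Section 3 and Theorem \ref{thm:log} in Section 4.

\section{Preliminaries}
Put $d=k-1$ and $z=\theta_1$ for $\theta\in S^d$. The set $\{y\neq0\}$ with the metric $|y|^{-2}(dx^2+dy^2)$ is the product $\M=\Hy^{m+1}\times S^d$, where $\Hy^1=\R$. We write its points as $(\xi,\theta)$. For $v=|y|^{(n-2)/2}u$ we have
\begin{equation}\label{eq:lift}
J_c[u]=\int_\M(|\na v|^2+\lambda v^2),\qquad \lambda=\Lambda-\frac{m^2}4,
\end{equation}
and the integral on the right of \eqref{eq:HSM} is $\int_\M|v|^p$. Since $-\Delta\geq m^2/4$ on $\Hy^{m+1}$, the energy space is $H^1(\M)$ when $\Lambda>0$.

Symmetric decreasing rearrangement in either factor preserves order and does not increase the Dirichlet integral \cite{Ba}. Rearranging in $\theta$ a nonnegative function which depends on $\theta$ gives a function of $(\xi,z)$ which is nondecreasing and not constant in $z$. A further rearrangement in $\xi$ keeps these properties, because it preserves $\int v^2d\xi$ for each $z$.

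\begin{lemma}\label{lem:sign}
Let $v=v(\xi,z)\in H^1(\M)$ be a smooth positive solution of $-\Delta v=F(\xi,v)$, where $F_{vv}>0$. Suppose that $v_z\geq0$ and $v_z\not\equiv0$. Then
\[
\int_{S^d}z\,|\na_\theta v|^2d\theta>0\quad\text{for every }\xi .
\]
If moreover $F$ does not depend on $\xi$, and $v$ depends on $\xi$ only through the distance $r$ to a point, with $v_r\leq0$, then $\int_{S^d}z\,v_r^2\,d\theta\geq0$ for every $r$.
\end{lemma}

\begin{proof}
Let $H=-\Delta-F_v(\xi,v)$, and let a tilde denote composition with the reflection $\theta_1\mapsto-\theta_1$. The function $w=(\theta_2\pa_1-\theta_1\pa_2)v=\theta_2v_z$ belongs to $L^2(\M)$ and solves $Hw=0$. It vanishes on the boundary of $\M^+=\{\theta_2>0\}$, and is positive in $\M^+$ by the strong maximum principle. Hence the quadratic form of $H$ is nonnegative on $C_0^\infty(\M^+)$, and $v>\tilde v$ for $z>0$. On $D=\M^+\cap\{z>0\}$ we get
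\[
H(\tilde w-w)=\big(F_v(\xi,\tilde v)-F_v(\xi,v)\big)\tilde w<0,
\]
and $\tilde w-w=0$ on $\pa D$. Let $\psi=(\tilde w-w)_+$ on $D$, extended by zero. For a cut-off function $\chi$,
\[
0\leq\langle H(\chi\psi),\chi\psi\rangle=\int_D\chi^2\psi\,H(\tilde w-w)+\int_D|\na\chi|^2\psi^2 .
\]
Letting $\chi\uparrow1$ with $\|\na\chi\|_\infty\to0$ gives $\psi=0$. The strong maximum principle then gives $w>\tilde w$ in $D$. Thus $v_z(\xi,z)>v_z(\xi,-z)>0$ for $0<z<1$. Since $|\na_\theta v|^2=(1-z^2)v_z^2$, the first assertion follows.

For the second, let $(r,\vartheta)$ be polar coordinates on $\Hy^{m+1}$. The function $w=-\vartheta_1v_r$ is the derivative of $v$ along a Killing field of $\Hy^{m+1}$, so $Hw=0$. The same argument with $\M^+=\{\vartheta_1>0\}$ gives $|v_r(r,z)|\geq|v_r(r,-z)|$ for $z>0$.
\end{proof}

Given a positive weight $\om(r)$, we write
\[
B=\om'/\om,\qquad \delta g=g'+Bg,\qquad Lg=g''+Bg' .
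\]

\begin{lemma}\label{lem:id}
Let $f(r,\theta)$ be a smooth solution of $Lf+\nu(r)\Delta_\theta f+G'(f)=0$. With all integrals over $S^d$, put
\[
Q=\int zf^2,\quad R=\int zf_r^2,\quad T=\int z|\na_\theta f|^2,\quad
P=\int f_r\,\na_\theta z\cdot\na_\theta f,\quad K=\int zG(f).
\]
Then
\begin{align}
\tfrac12(LQ-d\nu Q)&=R+\nu T-\int zfG'(f),\label{eq:id1}\\
\delta P&=\tfrac d2R+\tfrac{d-2}2\nu T-dK,\label{eq:id2}\\
\tfrac12R'+BR+K'&=\nu\big(P+\tfrac12T'\big).\label{eq:id3}
\end{align}
\end{lemma}

\begin{proof}
Multiply the equation by $zf$, by $\na_\theta z\cdot\na_\theta f$ and by $zf_r$, respectively, and integrate over $S^d$. Since $\na_\theta^2z=-z\,\mathrm{Id}$, we have $\int\na_\theta z\cdot\na_\theta g=d\int zg$ for every $g$, and
\[
\int zf\Delta_\theta f=-T-\tfrac d2Q,\quad
\int(\na_\theta z\cdot\na_\theta f)\Delta_\theta f=T-\tfrac d2T,\quad
\int zf_r\Delta_\theta f=-P-\tfrac12T' .
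\]
The three identities follow.
\end{proof}

The next elementary fact will replace explicit formulas.

\begin{lemma}\label{lem:elem}
Let $Y\in C^1(0,\infty)$ have nonnegative lower limits at $0$ and at $\infty$. Suppose that $Y'=w\Gamma$, where $w>0$ and $\Gamma$ is nonincreasing on every interval on which $Y<0$. Then $Y\geq0$.
\end{lemma}

\begin{proof}
On a maximal interval where $Y<0$, the function $Y$ tends to $0$ at both ends. So $\Gamma$ is negative at some point of it and positive at a later one, which is impossible.
\end{proof}

\section{Proof of Theorem \ref{thm:power}}
Put $\ga=2/(p-2)$, so that $p\ga=2\ga+2$ and $2\ga>m+d-1$. Equation \eqref{eq:beta} says that $\be$ is the positive zero of $q(t)=(2\ga+1)t^2-mt-d$, or equivalently that
\begin{equation}\label{eq:beta2}
\be(\be+m)+d=p\ga\be^2 .
\end{equation}
For $t_0=(m+d-1)/(2\ga)<1$ we have $q(t_0)=(t_0-1)(t_0+d)<0<q(1)$. Hence $t_0<\be<1$, which proves the last assertion of the theorem.

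Suppose that some extremal is not cylindrically symmetric. Extremals do not change sign. After the two rearrangements of Section 2 and multiplication by a constant, we obtain a positive solution $v=v(r,z)\in H^1(\M)$ of
\[
-\Delta v+\lambda v=v^{p-1}
\]
which satisfies all the assumptions of Lemma \ref{lem:sign}. Since $p$ is subcritical, $v$ is smooth and tends to $0$ as $r\to\infty$. We apply Lemma \ref{lem:id} with
\[
f=v,\qquad \om=\sinh^mr,\qquad \nu=1,\qquad G(v)=\frac{v^p}p-\frac{\lambda v^2}2 .
\]
Then $\int zvG'(v)=pK+\lambda Q/\ga$. By Lemma \ref{lem:sign} and the monotonicity in $z$,
\begin{equation}\label{eq:signs}
T>0,\qquad R\geq0,\qquad Q\geq0 .
\end{equation}

Let $b$ be the solution of $Lb=\be(\be+m)b$ with $b(0)=1$ and $b'(0)=0$. It is positive and increasing. The function $\ka=b'/b$ solves $\ka'+\ka^2+m\ka\coth r=\be(\be+m)$, and $\be\tanh r$ is a supersolution of this equation because $\be<1$. Therefore
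\begin{equation}\label{eq:b}
0\leq b'\leq\be b\tanh r,\qquad b\leq e^{r}.
\end{equation}
Put $E=\frac12(R-T)+K$. By \eqref{eq:id3}, $E'=P-BR$. Using \eqref{eq:id2}, \eqref{eq:id1} and \eqref{eq:beta2}, we find
\begin{align*}
\delta(b'E-bP)&=\Big(\frac{\be(\be+m)-d}2\,b-Bb'\Big)R+\Big(1-\frac{p\ga\be^2}2\Big)bT+p\ga\be^2\,bK,\\
\frac12\delta(bQ'-b'Q)&=b\Big(R+T-pK+\Big(\frac{d-\be(\be+m)}2-\frac\lambda\ga\Big)Q\Big).
\end{align*}
Define
\[
\Psi=\om\Big(b'E-bP+\frac{\ga\be^2}2(bQ'-b'Q)\Big).
\]
The terms with $K$ cancel in $\Psi'$. Since $d-\be(\be+m)=2\ga\be^2-2m\be$, we arrive at
\begin{equation}\label{eq:mono}
\frac{\Psi'}\om=m\big(\be b-b'\coth r\big)R+(1-\be^2)\,bT+\be^2\Big(\big(\ga\be-\tfrac m2\big)^2-\Lambda\Big)bQ .
\end{equation}
By \eqref{eq:range}, \eqref{eq:signs} and \eqref{eq:b}, $\Psi$ is strictly increasing. Also $\Psi(0)=0$, because $b'$, $P$ and $Q'$ vanish at $0$. We reach a contradiction by showing that $\Psi$ is integrable on $(1,\infty)$.

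The function $v_o=v-\tilde v$ is odd in $z$ and solves $(-\Delta+\lambda)v_o=Wv_o$, where $W\to0$ as $r\to\infty$. On odd functions, $-\Delta+\lambda\geq\Lambda+d>1$. Testing with $e^{2\min\{r,j\}}v_o$ and letting $j\to\infty$, as in Agmon's estimate, gives $e^rv_o\in H^1(\M)$. Each of $Q,Q',R,T,P,K$ changes sign when $v$ is replaced by $\tilde v$. Hence each is bounded in absolute value by
\[
C\int_{S^d}(v+|\na v|)(|v_o|+|\na v_o|)\,d\theta .
\]
By \eqref{eq:b} and the Cauchy--Schwarz inequality, $\int_1^\infty|\Psi|\,dr<\infty$. This proves Theorem \ref{thm:power}.

\section{Proof of Theorem \ref{thm:log}}
Put $V=c|y|^{-2}+\si\ln|y|$ and
\[
\F_c[u]=\int\big(|\na u|^2+Vu^2-u^2\ln u^2\big),\qquad\int u^2=1 .
\]
Optimizing over the dilations $t^{n/2}u(t\,\cdot)$ shows that the extremals of \eqref{eq:log} are the dilates of the minimizers of $\F_c$. The same holds in the symmetric class.

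We first remove the variable $x$. Write $u=u_1(y)u_2(x,y)$ with $u_1(y)=\|u(\cdot,y)\|_{L^2(\R^m)}$. Then
\[
\F_c[u]=\F_c[u_1]+\int_{\R^k}u_1^2\int_{\R^m}\big(|\na_xu_2|^2-u_2^2\ln u_2^2+|\na_yu_2|^2\big)dx\,dy .
\]
By the logarithmic Sobolev inequality and its equality cases \cite{Gr,Ca}, $u$ is a minimizer if and only if $u_1$ is a minimizer on $\R^k$ and $u_2=\pm\pi^{-m/4}e^{-|x-x_0|^2/2}$. So from now on $m=0$ and $r=|y|$.

For $c\geq0$, let $I(c)$ and $I_\rad(c)$ be the infima of $\F_c$ over all functions and over radial functions. The logarithmic Sobolev inequality bounds minimizing sequences in $H^1$, and $V\to\infty$ at infinity makes them precompact in $L^2$. Hence both infima are attained. Up to sign, minimizers are positive \cite{Va} and smooth in $\R^k\setminus\{0\}$. We multiply them by $e^{I/2}$ and $e^{I_\rad/2}$ respectively, and denote the results by $u$ and $U$. Both solve
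\begin{equation}\label{eq:EL}
-\Delta u+Vu=u\ln u^2,\qquad\text{and}\qquad\int u^2=e^{I(c)}\leq e^{I_\rad(c)}=\int U^2 .
\end{equation}
By Moser iteration they are bounded, locally uniformly in $c$. Since $V-\ln u^2\to\infty$, they decay at infinity, together with their gradients, faster than any exponential.

Define $\al\geq0$ by $\al(\al+d-1)=c$, so that $\sqrt\Lambda=\al+(d-1)/2$, and put
\[
\Phi=-\ln U^2,\qquad\om=r^dU^2,\qquad B=\frac dr-\Phi',\qquad X=r\Phi' .
\]
Equation \eqref{eq:EL} for $U$ and its derivative read
\begin{equation}\label{eq:Phi}
\Phi''+\frac dr\Phi'-\frac12\Phi'^2+2\Phi+2V=0,\qquad L\Phi'+\Big(2-\frac d{r^2}\Big)\Phi'=-2V' .
\end{equation}

Let $Y_j$ be a spherical harmonic of degree $j\geq1$. The second variation at $U$ in the direction $U(r)g(r)Y_j(\theta)$ is a positive multiple of
\[
\int_0^\infty\Big(g'^2+\frac{j(j+d-1)}{r^2}g^2-2g^2\Big)\om\,dr .
\]
Therefore $U$ is linearly stable if and only if $\mu\leq d$, where
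\[
\mu=\sup_{g\in C_0^\infty(0,\infty)}\frac{\int_0^\infty(2g^2-g'^2)\,\om\,dr}{\int_0^\infty g^2r^{-2}\om\,dr}.
\]
Approximating $g=1$ shows that $\mu>0$. In the variable $s=\ln r$, the number $-\mu$ is the bottom of the spectrum of
\begin{equation}\label{eq:Sch}
-\pa_s^2+\Lambda+r^2(\si\ln r+\Phi-2)\quad\text{on }L^2(\R),
\end{equation}
whose essential spectrum is $[\Lambda,\infty)$. So it is an eigenvalue, and the supremum corresponds to a positive solution $h$ of
\begin{equation}\label{eq:h}
Lh+\Big(2-\frac\mu{r^2}\Big)h=0 .
\end{equation}
The function $\zeta=rh'/h$ satisfies
\begin{equation}\label{eq:zeta}
r\zeta'+\zeta^2+(d-1-X)\zeta=\mu-2r^2 .
\end{equation}

We need the following routine asymptotics. Put $\zeta_\mu=\sqrt{\Lambda+\mu}-\sqrt\Lambda$ and $\zeta_d=\sqrt{\Lambda+d}-\sqrt\Lambda\leq1$. As $r\to0$, with positive constants $A_i$,
\begin{equation}\label{eq:zero}
u=r^\al\big(A_1+O(r^{\zeta_d})\big),\quad U=r^\al\big(A_2+O(r^2|\ln r|)\big),\quad h=r^{\zeta_\mu}\big(A_3+O(r^2|\ln r|)\big).
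\end{equation}
The remainders keep their order under $r\pa_r$ and $\na_\theta$. Indeed, the barriers $Cr^\al(1-r)$ and $\epsilon r^\al e^{Mr}$ show that $w=r^{-\al}u$ lies between two positive constants near $0$. Then $(\pa_s^2+2\sqrt\Lambda\,\pa_s+\Delta_\theta)w=O(r^2|\ln r|)$, and \eqref{eq:zero} follows by separation of variables and elliptic regularity.

As $r\to\infty$, the first equation in \eqref{eq:Phi} is a Riccati equation for $\Phi'$. Its solution would blow up or become negative unless $\Phi'\sim2\sqrt{\Phi+V}$. This, and then \eqref{eq:zeta} together with the integrability of $\om h^2r^{-2}$, gives
\begin{equation}\label{eq:infty}
\Phi'/r\to2,\qquad\zeta\to1\qquad(r\to\infty).
\end{equation}
By the equations, $\Phi$, $h$, $\zeta$ and their derivatives grow at most polynomially. Consequently all the boundary terms at infinity below vanish. Finally, $\om h'$ vanishes at both ends, and by \eqref{eq:h} it first increases and then decreases. Hence $h'>0$.

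\begin{lemma}\label{lem:unstable}
If $U$ is linearly stable, then $4\al\leq\si$.
\end{lemma}

\begin{proof}
Let $U_0=U/\|U\|_2$. Minimality under dilations gives $2J_c[U_0]=k+\si$. Stability, tested with $g=r$, gives $2\int r^2U_0^2\leq k$. Therefore
\[
0\leq\int_{\R^k}\Big(U_0'-\frac\al rU_0+rU_0\Big)^2=J_c[U_0]+\int_{\R^k}r^2U_0^2-k-2\al\leq\frac\si2-2\al.\qedhere
\]
\end{proof}

Let $\bar c$ be the value of $c$ for which $2\al=\si$. In the rest of this section $0\leq c<\bar c$.

\begin{lemma}\label{lem:shape}
\begin{description}
\item (i) $\Phi''\geq2$, and the positive radial minimizer $U$ is unique.
\item (ii) $\zeta$ is nondecreasing, and $0<\zeta\leq1$.
\item (iii) If $c>0$ and $\mu=d$, then $h'/\Phi''$ is nondecreasing and $\Phi'h'\leq\Phi''h$.
\end{description}
\end{lemma}

\begin{proof}
In each use of Lemma \ref{lem:elem}, the conditions at $0$ and $\infty$ follow from \eqref{eq:zero} and \eqref{eq:infty}.

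(i) Let $\phi=\Phi+2\al\ln r-r^2$, so that $\phi'(0)=0$. From \eqref{eq:Phi},
\[
(\om\phi'')'=\frac\om{r^2}\Big((d+2\al)\phi'-2(\si-2\al)r\Big).
\]
The bracket decreases wherever $\phi''<0$. Lemma \ref{lem:elem} gives $\phi''\geq0$, hence $\phi'\geq0$ and $\Phi''\geq2$.

If $Ue^\ell$ is another radial minimizer, then $L\ell+\ell'^2+2\ell=0$. Differentiating, we get
\[
(\om e^{2\ell}\ell'')'=\om e^{2\ell}\Big(\Phi''-2+\frac d{r^2}\Big)\ell' .
\]
Multiplying by $\ell'$ and integrating gives $\ell'=0$, and then $\ell=0$.

(ii) Let a dot denote the derivative with respect to $t=r^2$. By the proof of (i), $\dot X=2+\frac12(\phi''+\phi'/r)\geq2$. The first equation in \eqref{eq:Phi} becomes
\[
2t\dot X+(d-1)X-\tfrac12X^2+2t\Phi+2c+\si t\ln t=0,\qquad\dot\Phi=\frac X{2t}.
\]
Differentiating twice, we obtain
\[
\frac{d}{dt}\big(r^3\om\ddot X\big)=\frac{r^3\om}{2t^2}\Big(t(\dot X^2-\dot X)-X-\si\Big).
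\]
The derivative of the bracket is $\dot X(\dot X-2)+t(2\dot X-1)\ddot X$, which is positive wherever $\ddot X>0$. Lemma \ref{lem:elem}, applied to $-r^3\om\ddot X$, gives $\ddot X\leq0$. Next, differentiating \eqref{eq:zeta} yields
\[
\frac d{dt}\big(r\om h^2\dot\zeta\big)=\frac{r\om h^2}{2t}\big(\dot X\zeta-2\big).
\]
Since $\dot X$ is positive and nonincreasing and $\zeta>0$, the bracket decreases wherever $\dot\zeta<0$. Thus $\dot\zeta\geq0$, and $\zeta\leq1$ by \eqref{eq:infty}.

(iii) By \eqref{eq:Phi} and \eqref{eq:h}, for any value of $\mu$,
\begin{equation}\label{eq:wronsk}
\big(\om(\Phi''h-\Phi'h')\big)'=\om h\Big(\frac{4c}{r^3}-\frac{2\si}r+(d-\mu)\frac{\Phi'}{r^2}\Big).
\end{equation}
For $\mu=d$ the right hand side is $\om hr^{-3}(4c-2\si r^2)$, so Lemma \ref{lem:elem} gives $\Phi'h'\leq\Phi''h$. Now put $\eta=\Phi''/h'$. Differentiating the equations for $\Phi'$ and $h$ once more, we find
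\[
(\om h'^2\eta')'=\frac{2\om h'}{r^3}\Big(\si r-\frac{6c}r-d(\Phi'-\eta h)\Big).
\]
As $(\Phi'-\eta h)'=-\eta'h$, the bracket increases wherever $\eta'>0$. Also $\eta'<0$ near $0$, by \eqref{eq:zero} and $\al>0$. Lemma \ref{lem:elem}, applied to $-\om h'^2\eta'$, gives $\eta'\leq0$.
\end{proof}

We now compare an arbitrary minimizer $u$ with $U$. The quotient $f=u/U$ solves
\begin{equation}\label{eq:f}
Lf+r^{-2}\Delta_\theta f+2f\ln f=0 .
\end{equation}

\begin{lemma}\label{lem:compare}
Let $0<c<\bar c$. For every $\theta$, the function $r\mapsto\ln f(r,\theta)/h(r)$ is nondecreasing. Moreover
\begin{equation}\label{eq:hardy}
\int_{\R^k}\frac{u^2}{r^2}\leq\int_{\R^k}\frac{U^2}{r^2},
\end{equation}
with equality only if $u=U$.
\end{lemma}

\begin{proof}
We work on the cylinder, with $s=\ln r$ and $\na=(\pa_s,\na_\theta)$. Put $\ell=\ln f$ and
\[
\mathcal A=\pa_s^2+(d-1-X)\pa_s+\Delta_\theta+2\na\ell\cdot\na .
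\]
Equation \eqref{eq:f}, its derivative in $s$, and the derivative of \eqref{eq:zeta} give
\begin{gather*}
\mathcal A\ell=|\na\ell|^2-2r^2\ell,\qquad
\mathcal A\ell_s=(X_s-2r^2)\ell_s-4r^2\ell,\\
\mathcal A\zeta=X_s\zeta-4r^2+2\zeta_s(\ell_s-\zeta).
\end{gather*}
It follows that $Z=\ell_s/\zeta-\ell$ satisfies
\[
\mathcal AZ+\frac{2\zeta_s}\zeta Z_s-2r^2\Big(\frac2\zeta-1\Big)Z=-\frac{2\zeta_s}{\zeta^2}\,\ell_s^2-|\na\ell|^2 .
\]
By Lemma \ref{lem:shape}(ii), the right hand side is nonpositive and $2/\zeta-1>0$. The first two terms on the left equal $w^{-1}\mathrm{div}(w\na Z)$ with $w=r^{d-1}u^2\zeta^2$. By \eqref{eq:zero} and the decay at infinity, $\int wZ^2\,dsd\theta<\infty$. Testing with $\chi^2wZ_-$, for cut-off functions $\chi(s)\uparrow1$, gives $Z_-=0$. This is the first assertion, since $\pa_s(\ell/h)=\zeta Z/h$.

Write $g=\ell/h$. The expression $(f^2-1)/h=(e^{2hg}-1)/h$ is increasing in $g$, and strictly increasing in $h$ when $g\neq0$. Hence $N(r)=h^{-1}\int_{S^d}(f^2-1)\,d\theta$ is nondecreasing, and it vanishes identically only if $f\equiv1$. By \eqref{eq:EL}, $\int_0^\infty\om hN\,dr\leq0$. Suppose $N\not\equiv0$. Then either $N\leq0$, or $N$ changes sign at some $r_1$ and
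\[
\int_0^\infty\om hNr^{-2}dr<r_1^{-2}\int_0^\infty\om hN\,dr\leq0 .
\]
In both cases \eqref{eq:hardy} is strict.
\end{proof}

The core of the proof is the case of marginal stability.

\begin{proposition}\label{prop:marginal}
If $0<c<\bar c$ and $\mu=d$, then every minimizer of $\F_c$ is radial.
\end{proposition}

\begin{proof}
Suppose not. By rearrangement in $\theta$ there is a minimizer $u=u(r,z)$ with $u_z\geq0$ and $u_z\not\equiv0$. The function $v=r^{(d-1)/2}u\in H^1(\R\times S^d)$ solves $-\Delta v=F(s,v)$ with
\[
F(s,v)=-\Lambda v+e^{2s}v\big(\ln v^2-(\si+d-1)s\big),
\]
so Lemma \ref{lem:sign} applies. We use Lemma \ref{lem:id} for \eqref{eq:f}, with $\nu=r^{-2}$ and $G(f)=f^2(\ln f-\frac12)$. Put $\ka=h'/h$. Lemma \ref{lem:compare} says that $f_r\geq\frac\ka2G'(f)$. We multiply this by $\na_\theta z\cdot\na_\theta f\geq0$ and integrate over $S^d$. Together with Lemma \ref{lem:sign}, this gives
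\begin{equation}\label{eq:signs2}
P\geq\frac{d\ka}2K,\qquad T>0 .
\end{equation}

\emph{Step 1: an identity.} Since $fG'=2G+f^2$, equations \eqref{eq:id1} and \eqref{eq:id2} give $\frac d4(L+2-dr^{-2})Q=\delta P+r^{-2}T$. By \eqref{eq:h} with $\mu=d$,
\[
\delta\Big(hP-\frac d4(hQ'-h'Q)\Big)=h'P-\frac{hT}{r^2}.
\]
By \eqref{eq:id3}, the function $E=\frac d2R+dK-\frac d{2r^2}T$ satisfies
\[
E'=-dBR+\frac{dP}{r^2}+\frac{dT}{r^3}.
\]
For a function $a(r)$, define
\[
\Psi=\om\Big(aE+(Ba-a'+h)P-\frac d4(hQ'-h'Q)\Big).
\]
By \eqref{eq:id2} the terms with $R$ cancel in $\Psi'$, and
\begin{equation}\label{eq:main}
-\frac{\Psi'}\om=\big(a''-Ba'+\Phi''a-h'\big)P-2da'K+\big(h-\Phi'a+(d-1)a'\big)\frac T{r^2}.
\end{equation}

\emph{Step 2: the multiplier.} Put $a_*=h'/\Phi''>0$. Fix a large $\rho$, and let $a$ solve on $(0,\rho]$ the linear problem
\begin{equation}\label{eq:a}
a''-\Big(B+\frac4\ka\Big)a'+\Phi''a=h',\qquad a(\rho)=a_*(\rho),\quad a'(\rho)=0 .
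\end{equation}
We claim that
\begin{equation}\label{eq:claim}
a>0,\qquad a'\geq0,\qquad h-\Phi'a-a'\geq0\qquad\text{on }(0,\rho].
\end{equation}
Let $\tau=B+2/\ka$. From $\ka'=-\ka^2-\tau\ka+dr^{-2}$ and $\zeta\leq1\leq d$ we get
\[
\Theta:=\frac{2\tau}\ka-\tau'-\Phi''=\frac d{r^2}+\frac{2d}{\zeta^2}-2>0 .
\]
Thus $\tau\exp(-\int_1^r2/\ka)$ is strictly decreasing. It tends to $0$ at infinity, so $\tau>0$. The functions $w_1=a-a_*$ and $w_2=\tau w_1-a'$ vanish at $\rho$ and satisfy
\[
-w_1'=-\tau w_1+w_2+a_*',\qquad-w_2'=\Theta w_1-\frac2\ka w_2+\tau a_*' .
\]
For decreasing $r$ this system is cooperative, and its sources are nonnegative by Lemma \ref{lem:shape}(iii). Hence $w_1\geq0$, and so $a>0$. Next, $a''-(B+4/\ka)a'=-\Phi''w_1\leq0$ and $a'(\rho)=0$ give $a'\geq0$. Finally,
\[
(h-\Phi'a-a')'=-\Big(\frac dr+\frac4\ka\Big)a'\leq0,
\]
and the value at $\rho$ is $h-\Phi'h'/\Phi''\geq0$, again by Lemma \ref{lem:shape}(iii). This proves \eqref{eq:claim}.

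\emph{Step 3: conclusion.} With the choice \eqref{eq:a}, identity \eqref{eq:main} becomes
\[
-\frac{\Psi'}\om=\frac{4a'}\ka\Big(P-\frac{d\ka}2K\Big)+\big(h-\Phi'a+(d-1)a'\big)\frac T{r^2}.
\]
Both terms are nonnegative, by \eqref{eq:signs2} and \eqref{eq:claim}. Since $\al>0$, there is $r_0$, independent of $\rho$, with $\Phi'<0$ on $(0,r_0)$. There the coefficient of $T/r^2$ is at least $h$.

By \eqref{eq:claim}, $a=O(1)$ and $a'=O(1/r)$ as $r\to0$. By \eqref{eq:zero}, $r|f_r|+|\na_\theta f|=O(r^{\zeta_d})$. Hence
\[
\Psi=O\big(r^{d+2\al+2\zeta_d-2}\big)=O\big(r^{2\sqrt{\Lambda+d}-1}\big)\to0\qquad(r\to0).
\]
Consequently
\[
0<\int_0^{r_0}\frac{\om hT}{r^2}\,dr\leq-\Psi(\rho).
\]
Now $a'(\rho)=0$ and $a(\rho)=a_*(\rho)$ grows at most polynomially in $\rho$, while $u$ and $\na u$ decay faster than any exponential. So $\Psi(\rho)\to0$ as $\rho\to\infty$, a contradiction.
\end{proof}

{\bf Proof of Theorem \ref{thm:log}:} The functions $I$ and $I_\rad$ are concave. They are continuous at $0$ as well, since $C_0^\infty(\R^k\setminus\{0\})$ is dense in $H^1(\R^k)$ for $k\geq2$. By compactness and Lemma \ref{lem:shape}(i), $U$ depends continuously on $c\in[0,\bar c)$, in $L^2$ and locally uniformly on $(0,\infty)$. The potential in \eqref{eq:Sch} therefore varies continuously on compact sets, and it is bounded below by $\Lambda+r^2(\si\ln r-C)$. It follows that the negative eigenvalue $-\mu(c)$ is continuous on $[0,\bar c)$.

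For $c=0$ we have $\Phi'>0$, and integrating \eqref{eq:wronsk} gives
\[
(d-\mu)\int_0^\infty\frac{\om h\Phi'}{r^2}\,dr=2\si\int_0^\infty\frac{\om h}r\,dr .
\]
Thus $\mu(0)<d$. Let $c_*$ be the supremum of those $c$ for which some radial minimizer is linearly stable. By continuity and Lemma \ref{lem:unstable}, $0<c_*<\bar c$ and $\mu(c_*)=d$. Part (ii) holds by the definition of $c_*$, since a global minimizer is linearly stable.

Proposition \ref{prop:marginal} and Lemma \ref{lem:shape}(i) give part (i) for $c=c_*$. For $0<c<c_*$, consider
\[
D(c)=e^{I_\rad(c)}-e^{I(c)}\geq0 .
\]
Let $u$ be any minimizer at $c$. Use $u/\|u\|_2$ as a test function at $c+\epsilon$, and the normalized radial minimizer at $c+\epsilon$ as a test function at $c$. By Fatou's lemma, \eqref{eq:EL} and \eqref{eq:hardy}, the right derivative of $D$ satisfies
\[
D'_+(c)\geq\int_{\R^k}\frac{U^2}{r^2}-\int_{\R^k}\frac{u^2}{r^2}\geq0 .
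\]
So $D$ is nondecreasing. Since $D(c_*)=0$, it vanishes on $(0,c_*]$. Equality therefore holds in \eqref{eq:hardy}, and $u=U$. This proves (i).

It remains to prove \eqref{eq:cstar}. At $c=c_*$ put $M_j=\int_0^\infty\om hr^{-j}dr$. We have $\zeta_d<1$ and $d-1+2\al+\zeta_d=d/\zeta_d>1$. Hence $M_3$ is finite, and no boundary terms arise in what follows. Integrating \eqref{eq:wronsk} gives $2c_*M_3=\si M_1$. Multiplying \eqref{eq:h} by $\om/r$ and integrating gives
\[
\int_0^\infty\frac{\om h\zeta}{r^3}\,dr=dM_3-2M_1 .
\]
Therefore $4c_*=\si(d-\bar\zeta)$, where $\bar\zeta$ is the mean of $\zeta$ for the weight $\om hr^{-3}$. By Lemma \ref{lem:shape}(ii) and $\zeta(0)=\zeta_d<1$, we have $0<\bar\zeta<1$. This is \eqref{eq:cstar}, and the proof is complete.

\end{document}
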